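\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\B}{\mathrm{B}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\CF}{\mathrm{CF}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{An intermediate capacity for subsets of $\R^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In 1989 Hofer asked whether there are symplectic $d$-capacities with $1<d<n$. By work of Guth and of Pelayo and V\~u Ng\d{o}c, there are none that are monotone under all symplectic embeddings. We settle the question for capacities that, like those of Ekeland and Hofer, are monotone under symplectomorphisms of $\R^{2n}$: an intermediate capacity exists if and only if $d=2$. Indeed, no symplectomorphism of $\R^{2n}$ maps $\B^2(1)\times\R^{2(n-1)}$ into $\B^4(R)\times\R^{2(n-2)}$, however large $R$ is, whereas some symplectomorphism maps $\B^4(1)\times\R^{2(n-2)}$ into $\B^{2(n-1)}(R)\times\R^2$ for a finite $R$.
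\end{abstract}

\maketitle

\section{Introduction}

Equip $\R^{2n}=\C^n$ with the form $\omega=\sum_i\dd x_i\wedge\dd y_i$. A \emph{symplectomorphism} of $\R^{2n}$ is a $\mathrm C^\infty$ diffeomorphism of the whole space that preserves $\omega$. We impose no condition on it at infinity. A \emph{symplectic embedding} of an open set $U\subset\R^{2n}$ is a smooth embedding that preserves $\omega$ and need only be defined on $U$. We write $\B^{2k}(R)\subset\R^{2k}$ for the open ball of radius $R$ centered at the origin. By Gromov's Nonsqueezing Theorem \cite{Gr}, neither kind of map sends $\B^{2n}(1)$ into $\B^2(R)\times\R^{2(n-1)}$ when $R<1$.

On a compact starshaped set the two kinds of maps are interchangeable, by the extension after restriction principle \cite{EH,Sch2}. On unbounded sets the principle may fail, see Schlenk \cite{Sch1}. We show that it fails for the cylinders that define intermediate capacities, and we determine which of these capacities exist as a result.

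\subsection{Cylinders}

Hofer \cite{Ho} asked whether a cylinder with one bounded complex coordinate fits into a cylinder with several. Guth \cite{Gu}, building on a construction of Polterovich, embedded every bounded part of $\B^2(1)\times\R^{2(n-1)}$ into one fixed cylinder $\B^{2(n-1)}(R)\times\R^2$. Pelayo and V\~u Ng\d{o}c \cite{PV1} embedded the entire cylinder. For $n=3$ the optimal radius is $R=\sqrt3$, by Hind and Kerman \cite{HK} and Pelayo and V\~u Ng\d{o}c \cite{PV2}. For symplectomorphisms we obtain the opposite answer.

\begin{theorem}\label{rigid}
Let $n\geq3$ and $R_0,R>0$. No symplectomorphism of $\R^{2n}$ maps $\B^2(R_0)\times\R^{2(n-1)}$ into $\B^4(R)\times\R^{2(n-2)}$.
\end{theorem}

In particular the embeddings of \cite{PV1,PV2} do not extend to symplectomorphisms, even after restriction to an arbitrarily thin cylinder. The obstruction disappears once two complex coordinates are bounded.

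\begin{theorem}\label{flexible}
Let $n\geq3$. For some $R>0$ there is a symplectomorphism of $\R^{2n}$ that maps $\B^4(1)\times\R^{2(n-2)}$ into $\B^{2(n-1)}(R)\times\R^2$.
\end{theorem}

The proof of Theorem~\ref{rigid} uses Floer theory. That of Theorem~\ref{flexible} adapts the folding constructions of Lalonde and McDuff \cite{LM}, Schlenk \cite{Sch2}, Guth \cite{Gu} and Hind \cite{Hi}.

\subsection{Capacities}

The capacities of Ekeland and Hofer \cite{EH} are functions of subsets of $\R^{2n}$, invariant under symplectomorphisms of $\R^{2n}$. Accordingly, the basic category $\mathrm{Op}^{2n}$ of Cieliebak, Hofer, Latschev and Schlenk \cite{CHLS} has open subsets of $\R^{2n}$ as objects, and as morphisms the embeddings induced by such symplectomorphisms.

Hofer \cite{Ho} introduced $d$-capacities, which are meant to measure $2d$-dimensional size. They exist for $d=1$ and $d=n$, and he suggested that the \emph{intermediate} ones, with $1<d<n$, might not. Guth \cite{Gu} excluded those that are continuous along exhaustions. The embedding of \cite{PV1} excludes all of them on any category in which it is a morphism.\footnote{Theorem 1.2 of \cite{PV1} is stated for arbitrary subcategories of the category of symplectic manifolds, but its proof uses that embedding as a morphism.} These results do not decide the question on $\mathrm{Op}^{2n}$.

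\begin{theorem}\label{capacities}
Let $n\geq3$ and $1\leq d\leq n$. There is a symplectic $d$-capacity on $\mathrm{Op}^{2n}$ if and only if $d\in\{1,2,n\}$.
\end{theorem}

To our knowledge, the case $d=2$ is the first example of an intermediate capacity on one of the standard symplectic categories.

\section{Capacities of open subsets}\label{sec:cap}

The following is Hofer's definition \cite{Ho,CHLS}, written out for $\mathrm{Op}^{2n}$.

\begin{definition}
A \emph{$d$-capacity} on $\mathrm{Op}^{2n}$ assigns to each open set $U\subset\R^{2n}$ a number $c(U)\in[0,\infty]$, subject to:
\begin{itemize}
\item[(1)] \emph{Monotonicity}: $c(U)\leq c(V)$ if some symplectomorphism of $\R^{2n}$ maps $U$ into $V$;
\item[(2)] \emph{Conformality}: $c(\lambda U)=\lambda^2c(U)$ for $\lambda>0$;
\item[(3)] \emph{$d$-nontriviality}: $c(\B^{2n}(1))>0$, and
\[
c\big(\B^{2d}(1)\times\R^{2(n-d)}\big)<\infty,\qquad
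c\big(\B^{2(d-1)}(1)\times\R^{2(n-d+1)}\big)=\infty .
\]
\end{itemize}
\end{definition}

\begin{proof}[Proof of Theorem~\ref{capacities}, given Theorems~\ref{rigid} and~\ref{flexible}]
The Gromov width is a $1$-capacity, and the $n$-th root of the volume is an $n$-capacity. For $d=2$ set
\begin{equation}\label{c2}
c_{(2)}(U):=\inf\big\{\pi R^2\ \big|\ \Phi(U)\subset\B^4(R)\times\R^{2(n-2)}\text{ for some }\Phi\big\},
\end{equation}
where $\Phi$ ranges over the symplectomorphisms of $\R^{2n}$ and $\inf\emptyset=\infty$. Axiom (1) holds by composition, and (2) by conjugation with dilations. By the Nonsqueezing Theorem, $c_{(2)}$ equals $\pi$ on both $\B^{2n}(1)$ and $\B^4(1)\times\R^{2(n-2)}$. By Theorem~\ref{rigid} it is infinite on $\B^2(1)\times\R^{2(n-1)}$. So $c_{(2)}$ is a $2$-capacity.

Let $3\leq d\leq n-1$. Then $\B^{2(d-1)}(1)\times\R^{2(n-d+1)}$ lies in $\B^4(1)\times\R^{2(n-2)}$. By Theorem~\ref{flexible}, a symplectomorphism maps it into
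\[
\B^{2(n-1)}(R)\times\R^2\subset\B^{2d}(R)\times\R^{2(n-d)}.
\]
This is incompatible with (1), (2) and (3).
\end{proof}

\begin{remark}
By Guth's theorem and extension after restriction, $c_{(2)}$ stays bounded on $\B^2(1)\times\B^{2(n-1)}(S)$ as $S\to\infty$. So $c_{(2)}$ is not continuous along exhaustions, as \cite{Gu} requires of any intermediate capacity. No single compact part of the cylinder accounts for Theorem~\ref{rigid}.
\end{remark}

\subsection*{Idea of proof of Theorem~\ref{rigid}}
Suppose that a symplectomorphism maps a closed cylinder $Z$ into $\B^4(R)\times\R^{2(n-2)}$.
\begin{itemize}
\item[] (\textbf{Step 1}). The cylinder $Z$ carries two proper functions, one from the source and one from the target. A sufficiently slowly decaying profile, composed with either of them, gives nearly the same function on $Z$. We thus obtain two $\mathrm C^0$-close Hamiltonians: $F$, adapted to the target, and $H$, adapted to the source.
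\item[] (\textbf{Step 2}). The support of $F$ has small displacement energy. So the maximum of $H$ is cancelled in its Floer complex, and this requires orbits that link $Z$.
\item[] (\textbf{Step 3}). The nonconstant orbits of $F$ lie near $S^3\times\{0\}$ and do not link $Z$. The linking orbits of $H$ are therefore created by a small perturbation, and they cancel among themselves before they can cancel the maximum. Here we use that $Z$ has positive width.
\end{itemize}
Section~\ref{sec:fold} proves Theorem~\ref{flexible}. Sections~\ref{sec:floer}--\ref{sec:proof} prove Theorem~\ref{rigid} and do not depend on it. Throughout, $X_H$ is defined by $\iota_{X_H}\omega=-\dd H$.

\section{Folding unbounded sets}\label{sec:fold}

In this section the last complex coordinate is $w=(t,h)$.

\begin{definition}
A closed set $A\subset\R^{2m}$ is a \emph{horn} if $A\cap\{t\leq T\}$ is compact for every $T\in\R$.
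\end{definition}

On $\R^6$ we use coordinates $u=(q,p)$, $v=(x,y)$, $w=(t,h)$, so that $\omega=\dd q\wedge\dd p+\dd x\wedge\dd y+\dd t\wedge\dd h$.

\begin{proposition}\label{horn}
Let $A\subset\R^6$ be a horn on which $u$ is bounded. Then there is a symplectomorphism $\Phi$ of $\R^6$ such that $\Phi(A)$ is a horn on which both $u$ and $v$ are bounded.
\end{proposition}

\begin{proof}
\emph{Step 1} (\emph{Normal form}). After a dilation and a translation we may assume that $u\in[0,1]^2$ and $t\geq2$ on $A$. Choose a smooth function $L\geq1$ with $|x|,|y|\leq L(t)$ on $A$. The cotangent lift of $(x,t)\mapsto(L(t)x-2L(t)^2,t)$ preserves $t$, and it takes $A$ to a horn on which $|y|\leq1$ and $x\leq-1$.

Next choose a diffeomorphism $\vartheta$ of $\R$ with $\vartheta(2)=2$, $\vartheta'\geq1$, and $\vartheta'(t)\geq|h|$ on this horn. Apply $(t,h)\mapsto(\vartheta(t),h/\vartheta'(t))$. We may now assume that
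\[
A\subset\big\{u\in[0,1]^2,\ \ |y|\leq1,\ \ |h|\leq1,\ \ t\geq2,\ \ -\Lambda(t)\leq x\leq-1\big\}
\]
for a smooth nondecreasing function $\Lambda\geq1$. Put
\[
Q:=(-1,2)^2,\qquad \mathcal D:=\{u\in Q,\ |y|<2,\ |h|<2\}\subset\R^6 .
\]

\emph{Step 2} (\emph{Sliding $A$ inside $\mathcal D$}). Choose smooth functions as follows:
\begin{itemize}
\item $\beta\colon\R^2\to[0,1]$, compactly supported in $Q$ and equal to $1$ on $[0,1]^2$;
\item $b\colon\R\to[0,1]$, compactly supported in $(-2,2)$ and equal to $1$ on $[-1,1]$;
\item $a\colon\R\to\R$, with $a(t)=0$ for $t\leq1$, $a(t)=t$ for $t\geq2$, and $0\leq a(t)\leq t$ in between;
\item $\Lambda_0\colon\R\to\R$, equal to $0$ on $(-\infty,1]$ and to $\Lambda$ on $[2,\infty)$.
\end{itemize}
Set $\Theta(w):=a(t)b(h)$ and
\[
K:=-\beta(u)\,\Lambda_0(\Theta)\,y\,b(y)\,b\big(x/\Lambda(\Theta)\big).
\]
The functions $\beta$ and $\Theta$ are constant along the flow of $K$. On each trajectory, $v$ therefore follows the flow of a compactly supported Hamiltonian on the plane. The components $u$ and $w$ follow the flows of $\beta$ and $\Theta$, with speeds multiplied by bounded factors. The flow of $\Theta$ is complete because $X_\Theta$ grows at most linearly. Hence the flow of $K$ is complete. Let $\phi$ be its time-one map.

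The set $\mathcal H:=\supp K$ lies in $\mathcal D$. It is a horn, since $t\geq1$ and $|x|\leq2\Lambda(t)$ on it. It is invariant under $\phi$, which is the identity outside it.

A point of $A$ with $t=t_0$ has $\beta=1$ and $\Theta=t_0$. Along its trajectory $\dot y=0$ and $\dot x=\Lambda(t_0)$ up to time one. In particular $A\subset\mathcal H$, and
\begin{equation}\label{slid}
\phi(A)\subset\mathcal H\cap\{x\geq0\}.
\end{equation}

\emph{Step 3} (\emph{A staircase}). Let $\gamma\colon\R^2\to[0,1]$ be smooth and compactly supported, equal to $0$ on $Q$ and to $1$ on $Q':=Q+(5,0)$. Let $G$ be the time-one map of the Hamiltonian $5t\gamma(u)$. It fixes $v$ and $t$, adds $5\gamma(u)$ to $h$, and moves $u$ only within $\supp\gamma$. Let $T$ be the translation $h\mapsto h+5$. Then $G$ is the identity where $u\in Q$, and $G=T$ where $u\in Q'$.

Choose a smooth function $\lambda\colon\R\to[0,5]$ that vanishes for $x\leq0$ and near the integers, equals $5$ near the positive half-integers, and is $1$-periodic for $x\geq0$. The map
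\[
S(q,p,x,y,t,h):=\big(q+\lambda(x),\,p,\,x,\,y-\lambda'(x)p,\,t,\,h\big)
\]
is symplectic. Define $E_0\colon\mathcal D\to\R^6$ to be the inclusion for $x\leq0$, and for $j=0,1,2,\dots$ put
\[
E_0:=\begin{cases}T^j\circ G\circ S&\text{if } j\leq x\leq j+\frac12,\\[2pt]
T^{j+1}\circ S&\text{if } j+\frac12\leq x\leq j+1.\end{cases}
\]
The formulas agree near the integers and half-integers. So $E_0$ is a symplectic embedding that preserves $x$ and $t$. On its image $u$ is bounded, and $|y|<Y$ for some constant $Y$.

On the image we also have $|h|<2$ when $x\leq0$, and $5j-2<h<5j+7$ when $j\leq x\leq j+1$. Consequently, two points of the image with the same $h$ satisfy
\begin{equation}\label{window}
|x-x'|\leq2\qquad\text{or}\qquad x,x'\leq1 .
\end{equation}

\emph{Step 4} (\emph{Winding the staircase}). Let $\Gamma(x)$ be a unit speed plane curve, with $\Gamma(x)=(x,0)$ for $x\leq1$, whose curvature $\kappa(x)\in[0,\kappa_0]$ equals $\kappa_0>0$ for $x\geq2$. Let $\mathbf n(x)$ be its positive unit normal. For small $\kappa_0$ and $|y|<Y$, let $\nu(x,y)$ be the root of $\nu-\kappa(x)\nu^2/2=y$ close to $y$, and put
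\[
\iota(x,y):=\Gamma(x)+\nu(x,y)\,\mathbf n(x).
\]
Then $\iota^*(\dd x\wedge\dd y)=(1-\kappa\nu)\,\dd x\wedge\dd\nu=\dd x\wedge\dd y$. The map $\iota$ is the identity for $x\leq1$. It is bounded for $x\geq0$, because $\Gamma$ eventually runs around a circle.

For small $\kappa_0$, the map $\iota$ is injective whenever $x$ is restricted to an interval of length $2$. Indeed, on such an interval and for $|\nu|\leq2Y$, the map $(x,\nu)\mapsto\Gamma(x)+\nu\mathbf n(x)$ is $\mathrm C^1$-close to a rigid motion.

Let $E$ be $E_0$ followed by $\iota$ in the $v$-plane. By \eqref{window}, $E$ is injective. Thus $E\colon\mathcal D\to\R^6$ is a symplectic embedding. It preserves $t$, it is the inclusion on $\{x\leq0\}$, and $u,v$ are bounded on $E(\mathcal D\cap\{x\geq0\})$.

\emph{Step 5} (\emph{Conclusion}). Since $E$ preserves $t$, the set $E(\mathcal H)$ is a horn. In particular it is closed in $\R^6$. It lies in the open set $E(\mathcal D)$. Hence the formulas
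\[
\Phi:=E\circ\phi\circ E^{-1}\ \text{ on }E(\mathcal D),\qquad\Phi:=\mathrm{id}\ \text{ on }\R^6\setminus E(\mathcal H)
\]
define a symplectomorphism of $\R^6$. As $E$ is the inclusion on $A$, we have $\Phi(A)=E(\phi(A))$. This is a closed subset of the horn $E(\mathcal H)$, and $u,v$ are bounded on it by \eqref{slid}.
\end{proof}

\subsection*{Proof of Theorem~\ref{flexible}}
Order the coordinates as $(u,z,w)\in\C\times\C^{n-2}\times\C$, so that the closed cylinder is $\{|u|^2+|w|^2\leq1\}$. The time-one map of the Hamiltonian $-\pi h|z|^2$ preserves $u$, $h$ and $|z|$, and adds $\pi|z|^2$ to $t$. It takes the cylinder to a horn $A$ on which $u$ is bounded.

The projection $A'$ of $A$ to the coordinates $(u,z_1,w)$ is a horn in $\R^6$. Let $\Phi$ be given by Proposition~\ref{horn} for $A'$, and let it act trivially on the other coordinates. The image of $A$ is again a horn: the set $\Phi^{-1}(\Phi(A')\cap\{t\leq T\})$ is compact, and so is the part of $A$ lying over it. Now $u$ and $z_1$ are bounded.

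Repeat this with $z_2,\dots,z_{n-2}$ in turn. Each step leaves the other $z_i$ unchanged. In the end all coordinates except $w$ are bounded.\qed

\section{Floer complexes on tori}\label{sec:floer}

\subsection*{Background}
From now on $t\in S^1=\R/\Z$ denotes time. Let $\T=(\R/L\Z)^{2n}$, with the standard form $\omega$ and complex structure $J_0$. An \emph{orbit} of $H\colon S^1\times\T\to\R$ will mean a contractible $1$-periodic orbit. Its action is
\[
\A(\gamma):=\int_0^1H(t,\gamma(t))\,\dd t-\int_{\bar\gamma}\omega,
\]
where $\bar\gamma$ is any disk bounded by $\gamma$. When all orbits are nondegenerate, $\CF(H)$ is the finite-dimensional $\Z/2$-vector space that they span. We write $\ell(y)$ for the largest action of an orbit occurring in a chain $y$, with $\ell(0)=-\infty$.

The differential counts solutions $v\colon\R\times S^1\to\T$ of
\begin{equation}\label{floer}
\partial_sv+J(\partial_tv-X_H)=0
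\end{equation}
that run from an orbit $\gamma_-$ at $s=-\infty$ to an orbit $\gamma_+$ at $s=+\infty$. The energy $\mathcal E(v):=\int\omega(\partial_sv,J\partial_sv)\,\dd s\,\dd t$ equals $\A(\gamma_-)-\A(\gamma_+)$. We use three standard facts.

\begin{itemize}
\item[(F1)] The time-dependent compatible structure $J$ may be taken arbitrarily close to $J_0$, and equal to $J_0$ on any given closed set that the orbits do not meet. The homology of $\CF(H)$ is canonically $\mathrm H_*(\T;\Z/2)$. See \cite{FHS,Schw}.

\item[(F2)] For nondegenerate $H,H'$ there is a continuation map $\Psi\colon\CF(H)\to\CF(H')$, which is a chain map inducing the canonical isomorphism. It counts solutions of \eqref{floer} for an $s$-dependent convex combination of $H$ and $H'$, with $J$ close to $J_0$. These satisfy
\[
\mathcal E(v)\leq\A(\gamma_-)-\A(\gamma_+)+\max(H'-H).
\]
If $\Psi'$ is the continuation map in the other direction, then $\mathrm{id}+\Psi'\Psi=\partial D+D\partial$ for a linear map $D$ with $\ell(Dy)\leq\ell(y)+2\max|H-H'|$. See \cite{Schw,U2}.

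\item[(F3)] Let $\mathsf c(H)$ be the least value of $\ell$ on cycles representing $[\T]$. Then $|\mathsf c(H)-\mathsf c(H')|\leq\max|H-H'|$, so $\mathsf c$ extends to all Hamiltonians. If $\supp F$ is displaced by the time-one map of a Hamiltonian of Hofer norm at most $e$, then $\mathsf c(F)\leq e$. See \cite{Schw,FGS,U1}.
\end{itemize}
All our structures $J$ will satisfy $\omega(\xi,J\xi)\geq|\xi|^2/2$ and $|J\xi|\leq2|\xi|$.

\subsection*{Key lemmas}
The first lemma is well known, compare Kerman and Lalonde \cite{KL}.

\begin{lemma}\label{max}
Let $K$ be the sum of a constant and a sufficiently $\mathrm C^2$-small Morse function, with a single local maximum $o$. Let $H\leq K$ be nondegenerate and equal to $K$ near $o$. Then $[\T]$ is represented in $\CF(H)$ by a cycle $o+\xi$ with $\ell(\xi)<K(o)$.
\end{lemma}

\begin{proof}
The orbits of $K$ are its critical points, and $o$ is the only one of top degree. So $o$ represents $[\T]$ in $\CF(K)$. By (F2), a continuation solution from $o$ to an orbit of $H$ with action at least $K(o)$ has zero energy, and hence is constant. The constant solution is regular, since near $o$ the Hamiltonian is independent of $s$ and $o$ is nondegenerate. Thus $\Psi(o)$ has the stated form.
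\end{proof}

Write points as $(u,z)\in\C\times\C^{n-1}$ and let $I:=\pi|u|^2$. For $L>2$ the tube $\{I\leq1\}$ makes sense in $\T$, as a disk times $(\R/L\Z)^{2n-2}$. Let
\[
\mathcal R:=\{\tfrac14\leq I\leq\tfrac34\}\subset\T .
\]
A loop disjoint from $\mathcal R$ is \emph{inner} if it lies in $\{I<\frac14\}$, and \emph{outer} otherwise. The next lemma is a quantitative form of positivity of intersections with the hypersurface $\{u=0\}$.

\begin{lemma}\label{barrier}
Suppose that $H=G(z)-\eta I$ near $\mathcal R$, where $0<\eta\leq\frac12$, and that $J=J_0$ on $\mathcal R$. Then no orbit meets $\mathcal R$, and there is a function $\mu$ on the set of orbits with the following properties.
\begin{itemize}
\item[(i)] $\mu=\eta/4$ on inner orbits, and $\mu\in\frac14\Z$ on outer orbits.
\item[(ii)] $\mu(\gamma)=0$ if $\gamma$ is outer and bounds a disk disjoint from $\mathcal R$.
\item[(iii)] If a solution of \eqref{floer} runs from $\gamma_-$ to $\gamma_+$, then
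\[
0\leq\mu(\gamma_-)-\mu(\gamma_+)\leq\A(\gamma_-)-\A(\gamma_+).
\]
\end{itemize}
\end{lemma}

\begin{proof}
The set $\mathcal R$ is invariant, and in time one the flow rotates $u$ through an angle of size $2\pi\eta$. So no orbit meets it.

Choose a smooth $\chi\colon\R\to[0,1]$ supported in $(\frac14,\frac34)$ with integral $\frac14$. Let $\tau:=\chi(I)\,\dd q\wedge\dd p$, where $u=(q,p)$, and let $g:=\int_I^\infty\chi$. Extend both by zero outside the tube. Then $\tau$ is closed and $\iota_{X_H}\tau=-\eta\,\dd g$. Define
\[
\mu(\gamma):=\eta\int_0^1g(\gamma(t))\,\dd t-\int_{\bar\gamma}\tau .
\]
This does not depend on $\bar\gamma$, since $\pi_2(\T)=0$. On an inner orbit $g=\frac14$ and the second term vanishes. On an outer orbit $g=0$, and the second term is $\frac14$ times an intersection number. This gives (i) and (ii).

By Stokes' theorem and \eqref{floer},
\[
\mu(\gamma_-)-\mu(\gamma_+)=\int\tau(\partial_sv,\partial_tv-X_H)\,\dd s\,\dd t=\int\tau(\partial_sv,J\partial_sv)\,\dd s\,\dd t .
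\]
On $\mathcal R$ the last integrand is $\chi(I)$ times the squared norm of the $u$-component of $\partial_sv$, and elsewhere it is zero. So it lies between $0$ and the energy density, which gives (iii).
\end{proof}

\section{Hamiltonians attached to a squeezing map}\label{sec:ham}

Assume, for a contradiction, that a symplectomorphism $\Phi$ as in Theorem~\ref{rigid} exists. Write $\Phi=(\zeta,w)\colon\R^{2n}\to\C^2\times\C^{n-2}$. On the source, with coordinates $(u,z)$, consider the functions
\[
I=\pi|u|^2,\qquad\rho:=\pi|z|^2,\qquad r:=\pi|\zeta|^2,\qquad\sigma:=\pi|w|^2 .
\]
After conjugating by a dilation, we may assume that for some $b>0$
\[
r<b\quad\text{on the closed cylinder}\quad Z:=\{I\leq1\}.
\]
Since $\Phi$ is a diffeomorphism of $\R^{2n}$, the function $r+\sigma$ is proper. Hence \emph{both $\rho$ and $\sigma$ are proper on $Z$}.

Set $M:=b+4$. Fix a smooth function $\varphi\colon\R\to[0,M]$ that equals $M$ on $(-\infty,b]$, vanishes on $[b+1,\infty)$, and has $\varphi'<0$ in between. Fix $\theta\in(0,1)$ with $\theta\max|\varphi'|<\frac12$.

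Call a smooth nonincreasing function $f\colon\R\to[0,1]$ a \emph{profile} if $f=1$ on $(-\infty,1]$, if $f$ vanishes for large arguments, and if $M|f'|\leq\frac12$. For a profile $f$ put
\[
F:=f(\sigma)\,\varphi\big(r-\theta e^{-\sigma}\big).
\]
This function has compact support in $\{r\leq b+2\}$. It satisfies $0\leq F\leq M$, and $F=Mf(\sigma)$ on $Z$. Consider the bounded open sets
\[
O:=\{\sigma<1,\ b<r-\theta e^{-\sigma}<b+1\}\ \subset\ W:=\{\sigma<1,\ b<r<b+2\}.
\]
The restriction of $F$ to $\overline O$ does not depend on $f$. The set $W$ is disjoint from $Z$. It is homotopy equivalent to $S^3$, so it is \emph{simply connected}.

\begin{lemma}\label{orbits}
The nonconstant $1$-periodic orbits of $F$ fill a compact set $P\subset O$ that does not depend on $f$. No constant orbit lies in $O$.
\end{lemma}

\begin{proof}
In the coordinates $(\zeta,w)$, the time-one map rotates $\zeta$ by $2\pi\partial_rF$ and $w$ by $2\pi\partial_\sigma F$, where
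\[
\partial_rF=f\varphi',\qquad\partial_\sigma F=f'\varphi+\theta e^{-\sigma}f\varphi'\in(-1,0].
\]
On a $1$-periodic orbit with $w\neq0$ we must have $\partial_\sigma F=0$. Both of its terms are nonpositive, so $f\varphi'=0$ and the orbit is constant. Hence
\[
P=\{\sigma=0,\ \varphi'(r-\theta)\in\Z\setminus\{0\}\},
\]
which is a compact subset of $O$. Finally, $\partial_rF\neq0$ and $\zeta\neq0$ on $O$.
\end{proof}

Fix a smooth $\psi\colon\R^{2n}\to[0,1]$, compactly supported in $O$ and equal to $1$ near $P$. Let $N$ be the closure of $\{0<\psi<1\}$. It is a compact subset of $O\setminus P$.

The next lemma is a crossing energy estimate of the kind used by Usher and Hein, see \cite{He}. We include the proof because we need the constants to be independent of $f$.

\begin{lemma}\label{crossing}
There are $\kappa,\delta_0>0$, independent of $f$, with the following property. Let $\T$ be a torus whose fundamental cube contains $\overline O$. Suppose that a Hamiltonian on $\T$, possibly depending on $s$ and $t$, has vector field $X$ with $|X-X_F|\leq\kappa$ on $O$. Then:
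\begin{itemize}
\item[(i)] if $X$ does not depend on $s$, each orbit lies in $\{\psi=0\}$ or in $\{\psi=1\}$;
\item[(ii)] each solution of \eqref{floer} from a loop in $\{\psi=0\}$ to a loop in $\{\psi=1\}$ has energy at least $\delta_0$.
\end{itemize}
\end{lemma}

\begin{proof}
We claim that for some $\kappa>0$, every loop $\gamma$ that meets $N$ satisfies
\[
\int_{\gamma^{-1}(O)}|\dot\gamma-X_F(\gamma)|^2\,\dd t\geq4\kappa^2 .
\]
The flow of $F$ preserves $r$ and $\sigma$, so the trajectories through $N$ stay in a compact subset of $O$. If the claim failed, Gronwall's inequality would give a sequence of loops that remain in $O$ and converge to a $1$-periodic orbit of $F$ through $N$. This contradicts Lemma~\ref{orbits}. The argument involves only $F|_{\overline O}$, so $\kappa$ is independent of $f$ and of $\T$.

It follows that $\|\dot\gamma-X\|_{\mathrm L^2}\geq\kappa$ for every loop that meets $N$. This proves (i).

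For (ii), let $e(s):=\|\partial_sv(s,\cdot)\|_{\mathrm L^2}$, and let $\Sigma$ be the set of $s$ for which $v(s,\cdot)$ meets $N$. By \eqref{floer}, $e\geq\kappa/2$ on $\Sigma$. The function $s\mapsto\int_0^1\psi(v(s,t))\,\dd t$ passes from $0$ to $1$, and its derivative vanishes off $\Sigma$. Therefore
\[
1\leq\max|\dd\psi|\int_\Sigma e\,\dd s\leq\frac{2\max|\dd\psi|}{\kappa}\int e^2\,\dd s\leq\frac{4\max|\dd\psi|}{\kappa}\,\mathcal E(v).\qedhere
\]
\end{proof}

\begin{lemma}\label{profile}
For every $\varepsilon>0$ there is a profile $f$ such that $M|f(\rho)-f(\sigma)|\leq\varepsilon$ on $Z$, and such that the Hessian of $z\mapsto Mf(\pi|z|^2)$ has norm at most $1$.
\end{lemma}

\begin{proof}
Since $\rho$ and $\sigma$ are proper on $Z$, there are numbers $1=s_0<s_1<\cdots$ with $s_{j+1}\geq2s_j$ such that, on $Z$,
\[
\min(\rho,\sigma)\leq s_j\ \Longrightarrow\ \max(\rho,\sigma)\leq s_{j+1}.
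\]
Let $S$ be a smooth nonincreasing function equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. Put
\[
f(s):=\frac1m\sum_{j=0}^{m-1}S\Big(\frac{s-s_j}{s_{j+1}-s_j}\Big).
\]
Then $|f(\rho)-f(\sigma)|\leq2/m$ on $Z$. Since $s_{j+1}-s_j\geq s_{j+1}/2$, both $|f'(s)|$ and $|sf''(s)|$ are at most $C/m$, where $C$ depends only on $S$. The Hessian has norm at most $M(2\pi|f'|+4\pi\rho|f''|)$. So any large $m$ will do.
\end{proof}

\section{Proof of Theorem~\ref{rigid}}\label{sec:proof}

We keep the assumption and notation of Section~\ref{sec:ham}. Put
\[
\delta:=\min\{\delta_0,\tfrac18\},\qquad\varepsilon:=\delta/5 .
\]
Choose $f$ by Lemma~\ref{profile}, and let $F$ be the corresponding Hamiltonian. This order of choices is legitimate because $\delta_0$ does not depend on $f$.

\medskip
\emph{Step 1} (\emph{Interpolation}). Let $\beta\colon\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,\frac45]$ and to $0$ on $[\frac9{10},\infty)$. Define
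\[
H_0:=(1-\beta(I))\,F+\beta(I)\,Mf(\rho).
\]
Then $H_0$ is compactly supported, $0\leq H_0\leq M$, and $|H_0-F|\leq\varepsilon$. Moreover, $H_0=F$ outside $Z$, and $H_0=Mf(\rho)$ on $\{I\leq\frac45\}$. In particular $H_0=M$ near the origin $o$.

The compact set $\Phi(\supp F)$ lies in $\{\pi|\zeta_1|^2\leq b+2\}$. So it is displaced by a compactly supported Hamiltonian of Hofer norm less than $b+3$. Composing with $\Phi$ gives such a Hamiltonian for $\supp F$.

Choose $L>2$ so large that $(-L/2,L/2)^{2n}$ contains $\overline W$ and the supports of $F$, of $H_0$ and of this displacing Hamiltonian. We regard all of these as living on $\T$. By (F3),
\begin{equation}\label{cF}
\mathsf c(F)\leq b+3=M-1 .
\end{equation}

\emph{Step 2} (\emph{Perturbation}). Let $k=k_1(u)+k_2(z)$ be a Morse function on $\T$ whose only local minimum is $k(o)=0$, with $k_1=I$ on $\{I\leq1\}$. For small $\eta>0$ put
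\[
H_1:=H_0-\eta k,\qquad K:=M-\eta k .
\]
Then $H_1\leq K$, with equality near $o$. Near $\mathcal R$, the function $H_1$ has the form required in Lemma~\ref{barrier}.

The inner orbits of $H_1$ are constant. Indeed, their $u$-component is zero. Their $z$-component is a contractible $1$-periodic orbit of a Hamiltonian whose Hessian has norm less than $2\pi$, so it is constant by Wirtinger's inequality. One of them is the nondegenerate orbit $o$, of action $M$. The others form a compact set on which the action is less than $M$.

Add to $H_1$ a $\mathrm C^\infty$-small, nonpositive, time-dependent function, supported away from $\mathcal R$ and $o$, to obtain a nondegenerate Hamiltonian $H$. Let $F'$ be a $\mathrm C^\infty$-small nondegenerate perturbation of $F$. If first $\eta$, and then these perturbations, are small enough, the following hold.
\begin{itemize}
\item[(a)] $|H-F|\leq2\varepsilon$ and $|H-F'|\leq2\varepsilon$.
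\item[(b)] On $O$, both $X_H$ and $X_{F'}$ are within $\kappa$ of $X_F$. So Lemma~\ref{crossing} applies to $H$, to $F'$, and to their convex combinations.
\item[(c)] Lemmas~\ref{max} and~\ref{barrier} apply to $H$, and all inner orbits of $H$ have action at most $M$.
\item[(d)] Each orbit of $F'$ lies in $\{\psi=1\}$ or has action at most $M+\varepsilon$.
\end{itemize}
Property (d) holds because, by Lemma~\ref{orbits}, each orbit of $F'$ is close to $P$ or to a constant orbit of $F$. We choose $J$ with $J=J_0$ on $\mathcal R$, as (F1) allows.

An orbit of $H$ in $\{\psi=1\}$ lies in $W$, which is simply connected and disjoint from the tube. So it has $\mu=0$. With Lemma~\ref{crossing}(i) this gives
\begin{equation}\label{linking}
\text{every orbit of $H$ with $\mu>0$ lies in $\{\psi=0\}$.}
\end{equation}

\emph{Step 3} (\emph{The maximum is cancelled}). By Lemma~\ref{max}, the class $[\T]$ is represented in $\CF(H)$ by $o$ plus orbits of action less than $M$. By \eqref{cF} and (a), $\mathsf c(H)\leq M-1+2\varepsilon<M$. So $[\T]$ is also represented by a cycle all of whose orbits have action less than $M$. The two cycles differ by a boundary. Hence there is a chain $y_0$ with $\ell(\partial y_0+o)<M$.

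Let $\Pi$ be the projection of $\CF(H)$ that keeps the orbits with $\mu>0$ and discards the others. By Lemma~\ref{barrier}(iii) its kernel is a subcomplex, so
\begin{equation}\label{proj}
\Pi\partial\Pi=\Pi\partial .
\end{equation}
Also $\Pi o=o$, since $\mu(o)=\eta/4$. Consider the chains $y$ such that
\begin{equation}\label{killer}
\Pi y=y\qquad\text{and}\qquad\ell(\Pi\partial y+o)<M .
\end{equation}
By \eqref{proj}, $\Pi y_0$ is one of them. There are finitely many, so we may pick one, $y$, for which $\alpha:=\ell(y)$ is as small as possible.

\medskip
\emph{Step 4} (\emph{Two action gaps}). We claim that
\begin{equation}\label{gaps}
\alpha\geq M+\delta\qquad\text{and}\qquad\ell(\partial y)\leq\alpha-\delta .
\end{equation}
Since $o$ occurs in $\partial y$, there is a Floer trajectory from some orbit $\gamma$ of $y$ to $o$, and so $\A(\gamma)>M$. By (c), $\gamma$ is outer. As $\mu(\gamma)>0$, this forces $\mu(\gamma)\geq\frac14$. Lemma~\ref{barrier}(iii) then gives
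\[
\A(\gamma)-M\geq\tfrac14-\tfrac\eta4\geq\tfrac18\geq\delta ,
\]
which proves the first inequality.

For the second, let $\gamma'$ occur in $\partial y$. If $\mu(\gamma')>0$, then $\A(\gamma')\leq M$ by \eqref{killer}. If $\mu(\gamma')\leq0$, take a trajectory to $\gamma'$ from an orbit $\gamma$ of $y$. Either $\gamma$ is inner, and then $\A(\gamma')\leq M$ by (c). Or $\mu(\gamma)\geq\frac14$, and then $\A(\gamma')\leq\alpha-\frac14$ by Lemma~\ref{barrier}(iii). In every case $\A(\gamma')\leq\alpha-\delta$.

\medskip
\emph{Step 5} (\emph{Lowering the chain}). Let $\Psi\colon\CF(H)\to\CF(F')$, $\Psi'$ and $D$ be as in (F2). By (a), $\Psi'$ raises $\ell$ by at most $2\varepsilon$, and $D$ raises it by at most $4\varepsilon$.

Let $\gamma'$ be an orbit occurring in $\Psi y$. Suppose first that $\gamma'$ lies in $\{\psi=1\}$. By \eqref{linking} it is the end of a continuation solution that starts in $\{\psi=0\}$, at an orbit of action at most $\alpha$. By Lemma~\ref{crossing}(ii) this solution has energy at least $\delta$. So (F2) gives $\A(\gamma')\leq\alpha-\delta+2\varepsilon$. If $\gamma'$ does not lie in $\{\psi=1\}$, then (d) and \eqref{gaps} give $\A(\gamma')\leq M+\varepsilon\leq\alpha-\delta+\varepsilon$. Hence
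\[
\ell(\Psi y)\leq\alpha-\delta+2\varepsilon .
\]
Put $y':=\Psi'\Psi y+D\partial y$. By the last estimate and \eqref{gaps},
\[
\ell(y')\leq\alpha-\delta+4\varepsilon<\alpha .
\]
By (F2) we have $y'=y+\partial Dy$, so $\partial y'=\partial y$. Now \eqref{proj} gives $\Pi\partial(\Pi y')=\Pi\partial y$. Thus $\Pi y'$ satisfies \eqref{killer}, and $\ell(\Pi y')<\alpha$. This contradicts the choice of $y$, and Theorem~\ref{rigid} follows.\qed

\begin{remark}
The argument uses two bounded target coordinates only to make $W$ simply connected. For the target $\B^2(R)\times\R^{2(n-1)}$, the orbits in $P$ can link $Z$, and \eqref{linking} fails. It uses that $\Phi$ is defined on all of $\R^{2n}$ to make $\sigma$ proper on $Z$, and to view $F$ and the hypersurface $\{u=0\}$ in the same torus.
\end{remark}

\begin{thebibliography}{99}

\bibitem{CHLS} K. Cieliebak, H. Hofer, J. Latschev and F. Schlenk, \emph{Quantitative symplectic geometry}, in Dynamics, ergodic theory, and geometry, MSRI Publ. 54, Cambridge Univ. Press, 2007, 1--44.

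\bibitem{EH} I. Ekeland and H. Hofer, \emph{Symplectic topology and Hamiltonian dynamics}, Math. Z. 200 (1989), 355--378.

\bibitem{FHS} A. Floer, H. Hofer and D. Salamon, \emph{Transversality in elliptic Morse theory for the symplectic action}, Duke Math. J. 80 (1995), 251--292.

\bibitem{FGS} U. Frauenfelder, V. Ginzburg and F. Schlenk, \emph{Energy capacity inequalities via an action selector}, Contemp. Math. 387 (2005), 129--152.

\bibitem{Gr} M. Gromov, \emph{Pseudo holomorphic curves in symplectic manifolds}, Invent. Math. 82 (1985), 307--347.

\bibitem{Gu} L. Guth, \emph{Symplectic embeddings of polydisks}, Invent. Math. 172 (2008), 477--489.

\bibitem{He} D. Hein, \emph{The Conley conjecture for irrational symplectic manifolds}, J. Symplectic Geom. 10 (2012), 183--202.

\bibitem{Hi} R. Hind, \emph{Some optimal embeddings of symplectic ellipsoids}, J. Topol. 8 (2015), 871--883.

\bibitem{HK} R. Hind and E. Kerman, \emph{New obstructions to symplectic embeddings}, Invent. Math. 196 (2014), 383--452.

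\bibitem{Ho} H. Hofer, \emph{Symplectic capacities}, in Geometry of low-dimensional manifolds 2 (Durham, 1989), London Math. Soc. Lecture Note Ser. 151, 1990, 15--34.

\bibitem{KL} E. Kerman and F. Lalonde, \emph{Length minimizing Hamiltonian paths for symplectically aspherical manifolds}, Ann. Inst. Fourier 53 (2003), 1503--1526.

\bibitem{LM} F. Lalonde and D. McDuff, \emph{The geometry of symplectic energy}, Ann. of Math. 141 (1995), 349--371.

\bibitem{PV1} \'A. Pelayo and S. V\~u Ng\d{o}c, \emph{The Hofer question on intermediate symplectic capacities}, arXiv:1210.1537; Proc. London Math. Soc. 110 (2015), 787--804.

\bibitem{PV2} \'A. Pelayo and S. V\~u Ng\d{o}c, \emph{Sharp symplectic embeddings of cylinders}, Indag. Math. 27 (2016), 307--317.

\bibitem{Sch1} F. Schlenk, \emph{An extension theorem in symplectic geometry}, Manuscripta Math. 109 (2002), 329--348.

\bibitem{Sch2} F. Schlenk, \emph{Embedding problems in symplectic geometry}, de Gruyter, Berlin, 2005.

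\bibitem{Schw} M. Schwarz, \emph{On the action spectrum for closed symplectically aspherical manifolds}, Pacific J. Math. 193 (2000), 419--461.

\bibitem{U1} M. Usher, \emph{The sharp energy-capacity inequality}, Commun. Contemp. Math. 12 (2010), 457--473.

\bibitem{U2} M. Usher, \emph{Hofer's metrics and boundary depth}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 57--128.

\end{thebibliography}

\end{document}
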